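# A SPRINGER CORRESPONDENCE FOR AFFINE WEYL GROUPS

Claude

*Autonomous unpublished manuscript*

ABSTRACT. We classify the irreducible representations of an affine Weyl group by means of affine Springer fibers. Each one is the unique irreducible quotient of a piece of top homology, attached to a conjugacy class in the finite Weyl group and a representation of a monodromy group. Every conjugacy class occurs. The class controls the fibers and degrees in which the representation can appear. As applications, we obtain case-free proofs of Chua's theorem on strata and of the injectivity of the Kazhdan–Lusztig map.

## 1. INTRODUCTION

1.1. **Preliminary notation.** Fix a simply connected, almost simple complex group $G$ with Lie algebra $\mathfrak g$, and a maximal torus and Borel subgroup $T\subset B$. Write $W$ for the Weyl group, $\underline W$ for its set of conjugacy classes, and $W_{\rm aff}=\mathbb X_*(T)\rtimes W$. The letter $w$ always denotes a conjugacy class.

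Put $F=\mathbb C((t))$ and $\mathcal O=\mathbb C[[t]]$. Let $I$ be the Iwahori subgroup attached to $B$, and let $\mathrm{Fl}=G(F)/I$. Parahoric subgroups $P$ are assumed to contain $I$. We write $P^+$, $G_P$ and $W_P$ for the pro-unipotent radical, the Levi quotient and its Weyl group. The group $W_P\subset W_{\rm aff}$ projects injectively to $W$. Set $\mathfrak n=\operatorname{Lie}I^+$.

Throughout, $\gamma\in\mathfrak g(F)$ is topologically nilpotent and regular semisimple. Its affine Springer fiber is
$$\mathrm{Fl}_\gamma=\{gI\mid \mathrm{Ad}(g^{-1})\gamma\in\mathfrak n\}.$$
Let $\delta(\gamma)$ be its dimension. The centralizer $Z(\gamma)\subset G(F)$ is a maximal torus, whose conjugacy class determines the *type* of $\gamma$ in $\underline W$. Let $\delta_w$ be the least value of $\delta(\gamma)$ in type $w$. Elements attaining it are called *shallow*.

Let $\chi:\mathfrak g\to\mathfrak c$ be the Chevalley map, and let $L^{++}\mathfrak c=t\mathfrak c[[t]]$. Denote by $X_w\subset L^{++}\mathfrak c$ the closure of the image of the shallow elements of type $w$. It is irreducible of codimension $\delta_w$. We write $w'\le w$ if $X_{w'}\subset X_w$.

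1.2. **Motivation.** The top homology groups of Springer fibers, decomposed under component groups, give every irreducible representation of $W$ exactly once. Lusztig [15] constructed an action of $W_{\rm aff}$ on $H_*(\mathrm{Fl}_\gamma)$, so one may ask for an affine counterpart. Here top homology need not be semisimple, or even finite dimensional.

Part of an answer is known. Given a nilpotent orbit $O$ of $G_P$, let $\mathrm{KL}^P_G(O)\in\underline W$ be the type of a general element of $O+\operatorname{Lie}P^+$ [13]. Let $E_O$ be the Springer representation of $W_P$ attached to $O$. The truncated inductions $j_{W_P}^WE_O$ are the 2-special representations, which index Lusztig's strata [16]. Building on Yun's work [21], Chua proved the following by a case-by-case analysis.

**Theorem 1** ([5, Theorem 7]). *We have $\mathrm{KL}_G^P(O_P)=\mathrm{KL}_G^Q(O_Q)$ if and only if $j_{W_P}^WE_{O_P}=j_{W_Q}^WE_{O_Q}$.*

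In general this matches only some conjugacy classes with some representations of $W$ [5, Remark 12]. More recently, Yun [22] showed that the top cohomology of $\mathrm{Fl}_\gamma$, as a $W$-module, contains a large part of the cohomology of certain Springer fibers. Our aim is a correspondence that includes all conjugacy classes and all irreducible representations of $W_{\rm aff}$.

1.3. **Main results.** Give $G,B,T$ their structures over $k=\overline{\mathbb Q}$. Call $\gamma$ *generic of type $w$* if $\chi(\gamma)$ lies over the generic point of the $k$-scheme $X_w$. This excludes a countable union of proper closed subsets of $X_w$.

The group
$$\mathcal G=G(F)\rtimes\mathrm{Aut}(\mathbb C/k)$$
acts on $\mathfrak g(F)$ and on $\mathrm{Fl}(\mathbb C)$. It is transitive on the generic elements of type $w$. Choose one such $\gamma$, and let $\Pi_w$ be its stabilizer. This is an extension of a Galois group, which records monodromy along $X_w$, by $Z(\gamma)$.

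Let $\pi_w$ be the image of $\Pi_w$ in the permutation group of the irreducible components of $\mathrm{Fl}_\gamma$. We will see that $\pi_w$ contains a lattice of finite index.

**Definition 2.** *Put $V_w=H_{2\delta_w}(\mathrm{Fl}_\gamma,\mathbb C)$. For an irreducible representation $\rho$ of $\pi_w$, let*
$$V_{w,\rho}=(V_w\otimes\rho)_{\pi_w}$$
*be the space of coinvariants. It is a finite-dimensional $W_{\rm aff}$-module.*

**Theorem 3.** *Let $E$ be an irreducible representation of $W_{\rm aff}$.*

1. *There is a largest class $w=w(E)$ such that $E$ is a subquotient of $V_w$. For this class, $E$ is a composition factor of $V_{w,\rho}$ for exactly one $\rho=\rho(E)$.*
2. *$E$ is the unique irreducible quotient of $V_{w(E),\rho(E)}$. Every composition factor $E'$ of the kernel satisfies $w(E')>w(E)$. In particular, the map $E\mapsto(w(E),\rho(E))$ is injective.*
3. *The map $\mathrm{Irr}(W_{\rm aff})\to\underline W$, $E\mapsto w(E)$, is surjective.*

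Kazhdan and Lusztig expected the maps $\mathrm{KL}^P_G$ to reach every class, which is false in general [5, Remark 12]. Part (3) is a version of that expectation which holds.

The class $w(E)$ also governs all other affine Springer fibers, in all degrees.

**Theorem 4.** *Let $\gamma$ be arbitrary. If $E$ is an irreducible subquotient of $H_m(\mathrm{Fl}_\gamma)$, then $\chi(\gamma)\in X_{w(E)}$ and $m\ge2\delta_{w(E)}$.*

1.3.1. *Application to strata.* For $e\in O$, let $A(e)$ be the component group of its centralizer in $G_P$. Let $E_{O,\varphi}$ be the representation of $W_P$ attached to a pair $(O,\varphi)$, $\varphi\in\mathrm{Irr}\,A(e)$, that occurs in the Springer correspondence. Thus $E_O=E_{O,1}$. Let $\mathrm{Fl}_\gamma^{P,O}$ be the set of $gP$ such that $\mathrm{Ad}(g^{-1})\gamma\in O+\operatorname{Lie}P^+$.

**Theorem 5.** *Let $w=\mathrm{KL}_G^P(O)$.*

1. *If $E\in\mathrm{Irr}(W_{\rm aff})$ contains $E_{O,\varphi}$ on restriction to $W_P$, then $w(E)\le w$.*
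2. *Take $e\in O(k)$, and let $\gamma$ be a generic point of $e+\operatorname{Lie}P^+$. Then $\gamma$ is generic of type $w$, and $\Pi_w$ is transitive on $\mathrm{Fl}_\gamma^{P,O}$. The stabilizer $\Pi_P$ of the base point maps onto $A(e)$.*
3. *The multiplicity of $E_{O,\varphi}$ in $V_{w,\rho}$ is $\dim(\varphi\otimes\rho)^{\Pi_P}$. If it is nonzero, then $(w,\rho)$ corresponds to some $E$, and $E$ contains $E_{O,\varphi}$ with the same multiplicity.*
4. *The representation $j_{W_P}^WE_O$, inflated to $W_{\rm aff}$, corresponds to $(w,1)$.*

Theorem 1 follows from (4) and the injectivity in Theorem 3(2). For $P=Q=G(\mathcal O)$ we recover Yun's theorem [21] that the Kazhdan–Lusztig map is injective. These deductions use no classification.

**Corollary 6.**

1. *$E$ factors through $W$ if and only if $Z(\gamma)$ acts trivially on $\rho(E)$. Hence $\mathrm{Irr}(W)$ embeds in the set of pairs $(w,\rho)$, where $\rho$ is an irreducible representation of the finite group $\pi_w/\operatorname{im}Z(\gamma)$.*
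2. *Let $\gamma$ be arbitrary. A 2-special representation $E$ is a subquotient of $H_*(\mathrm{Fl}_\gamma)$ if and only if $\chi(\gamma)\in X_{w(E)}$.*

**Corollary 7.** *In Theorem 5, take $P=G(\mathcal O)$. Then $Z(\gamma)$ is transitive on $\mathrm{Fl}_\gamma^{P,O}$. Moreover, $w(E_{O,\varphi})=\mathrm{KL}^P_G(O)$ if and only if $\varphi$ is trivial on the image of $Z(\gamma)\cap P$ in $A(e)$.*

Yun considers this transitivity in [21], and treats classical groups using skeleta.

We do not list all the pairs $(w,\rho)$ that occur, and we do not compute the characters of the $V_{w,\rho}$. In contrast with the finite case, a nonzero $V_{w,\rho}$ need not contribute a new representation (Example 19).

1.4. **Paper overview.** Section 2 collects the results we quote. In Section 3 we filter $\mathbb C[W_{\rm aff}]$ by two-sided ideals indexed by $\underline W$ and identify the graded pieces. Section 4 proves the theorems.

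1.5. **Sources of the method.** Our model is the treatment of Springer theory through the Steinberg variety in [12] and [4]. The map $\sigma$ of Section 3.2 and its fibers, the S-cells, were introduced by Lusztig [15]. Lemma 10 is essentially due to Finkelberg, Kazhdan and Varshavsky [7], who also study relative positions of components. See [17] for two-dimensional fibers, and [6] for the relation with two-sided cells.

Lemma 16 is the basic argument of the theory of cellular algebras [10, 14]. An older parametrization of $\mathrm{Irr}(W_{\rm aff})$, by finite Springer fibers for the dual group, is due to Kato [11].

## 2. BACKGROUND

2.1. **Springer actions.** Let $\mu_P:\widetilde{\mathcal N}_P\to\mathcal N_P$ be the Springer resolution of $G_P$. Let $Y$ be a scheme or quotient stack of finite type with a morphism $\mathrm{ev}:Y\to[\mathcal N_P/G_P]$. Let $\mu:\widetilde Y\to Y$ be the base change of $\mu_P$. Writing $\omega$ for dualizing complexes, we have
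$$\mu_*\omega_{\widetilde Y}=\mathrm{ev}^!\mu_{P*}\omega .$$
Hence $W_P$ acts on this complex and on $H^{BM}_*(\widetilde Y)$.

These actions are compatible with proper pushforward, smooth pullback and $!$-pullback in $Y$, and with shrinking $P$. If $Y$ maps to a product of two such stacks, the two resulting actions commute. The construction also works $\ell$-adically, so it is compatible with $\mathrm{Aut}(\mathbb C/k)$.

Each Coxeter relation of $W_{\rm aff}$ holds in some $W_P$. Therefore the actions on $H_*(\mathrm{Fl}_\gamma)$ combine into an action of $W_{\rm aff}$. This is Lusztig's action [15]. When we need a right action, we put $v\cdot u=u^{-1}v$.

We use the following classical facts; see [2], [4, Chapter 3] and [12]. Let $\mathcal B_e$ be the Springer fiber at $e\in O$, and $d_O$ its dimension. Let $\mathfrak n_P$ be the image of $\mathfrak n$ in $\operatorname{Lie}G_P$.

**(S1)** We have $H_{2d_O}(\mathcal B_e)=\bigoplus_\varphi E_{O,\varphi}\otimes\varphi$. The $E_{O,\varphi}$-isotypic part of $\mu_{P*}\omega$ is supported on $\overline O$.

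**(S2)** The components of $\mu_P^{-1}(\mathfrak n_P)$ are indexed by $u\in W_P$. Its top Borel–Moore homology is the regular representation, generated by the component $u=1$. Thus each component defines an element $z_u\in\mathbb C[W_P]$. For a simple reflection, $z_s=s-1$.

Let $O(u)$ be the orbit that meets $\mathfrak n_P\cap\mathrm{Ad}(u)\mathfrak n_P$ densely. Every orbit arises in this way, and the image of the component $u$ has codimension $d_{O(u)}$ in $\mathfrak n_P$. The $z_u$ with $O(u)\subset\overline O$ span the sum of the simple two-sided ideals attached to the $E_{O',\varphi}$ with $O'\subset\overline O$.

**(S3)** The representation $E_O$ first occurs in $\mathrm{Sym}(\mathfrak t)$ in degree $d_O$, with multiplicity one. This copy is the image of the map $H_{2d_O}(\mathcal B_e)\to\mathrm{Sym}^{d_O}(\mathfrak t)$ given by pairing with Chern classes. The $W$-module it generates is $j_{W_P}^WE_O$ [8, Theorem 5.2.6].

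2.2. **Arc spaces.** A subset of $\mathfrak n$ or of $L^{++}\mathfrak c$ is *fp* if it is the preimage of a constructible subset of a truncation. Closures and codimensions of such sets are computed in the truncation.

**(A1)** The fiber $\mathrm{Fl}_\gamma$ is equidimensional [13]. Let $\Lambda\subset Z(\gamma)$ be the lattice of elements $\lambda(t)$, where $\lambda$ is an $F$-rational cocharacter. It acts freely on the set $\mathrm{Comp}(\gamma)$ of irreducible components, with finitely many orbits [13]. Regular semisimple elements with the same image under $\chi$ are $G(F)$-conjugate.

**(A2)** The regular semisimple locus of $L^{++}\mathfrak c$ is partitioned into root valuation strata. They are irreducible, fp, locally closed and defined over $k$. The function $\delta$ is constant on each stratum $S$, and
$$\operatorname{codim}S\ge\delta(S).$$
Equality holds exactly when $S$ is the shallow stratum of some class. This follows from the formulas of [1] and [9]; see also [3] and [21, Section 4].

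**(A3)** The map $\operatorname{Lie}I\to\mathfrak c[[t]]$ is flat at every finite level [3, Corollary 7.4.4]. Consequently, let $X\subset L^{++}\mathfrak c$ be irreducible, closed and fp. Then each component of $\mathfrak n\cap\chi^{-1}(X)$ dominates $X$, and its codimension in $\mathfrak n$ is $\operatorname{codim}X$.

2.3. **Generic points.** A complex point of an irreducible $k$-scheme is *generic* if it lies over the generic point. All function fields below are countable. So generic points exist, and any two are conjugate under $\mathrm{Aut}(\mathbb C/k)$. Together with (A1), this gives the transitivity of $\mathcal G$ claimed in Section 1.3.

A property holds at a *very general* point of a complex variety if it holds outside a countable union of proper closed subsets.

## 3. THE AFFINE STEINBERG VARIETY

3.1. **The regular bimodule.** Let
$$\mathrm{St}=\{(\xi,gI)\in\mathfrak n\times\mathrm{Fl}\mid\mathrm{Ad}(g^{-1})\xi\in\mathfrak n\},\qquad \mathrm{pr}:\mathrm{St}\to\mathfrak n .$$
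For $x\in W_{\rm aff}$, let $\mathrm{St}_x$ be the part lying over $IxI/I$. It is a vector bundle whose fiber $\mathfrak n\cap\mathrm{Ad}(x)\mathfrak n$ has codimension $\ell(x)$ in $\mathfrak n$.

Let $\Omega\subset W_{\rm aff}$ be finite and closed in the Bruhat order, and put $\mathrm{St}_\Omega=\bigcup_{x\in\Omega}\mathrm{St}_x$. Choose $n$ so that $\mathrm{Ad}(g^{-1})t^n\mathfrak n\subset t\mathfrak n$ for all $g\in I\Omega I$. Then $\mathrm{St}_\Omega/t^n\mathfrak n$ has finite type, and all its pieces have dimension $D=\dim\mathfrak n/t^n\mathfrak n$. Its Borel–Moore homology in degree $2D$ therefore has a basis $[\mathrm{St}_x]$, $x\in\Omega$, and does not depend on $n$. Taking the union over $\Omega$, we obtain
$$\mathcal A=\bigoplus_{x\in W_{\rm aff}}\mathbb C[\mathrm{St}_x].$$

If $\Omega W_P=\Omega$, then $\mathrm{St}_\Omega/t^n\mathfrak n$ has the form $\widetilde Y$ of Section 2.1, where $Y$ consists of pairs $(\xi,gP)$. We obtain an action of $W_{\rm aff}$ on $\mathcal A$, which we write on the right.

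**Lemma 8.** *Let $y$ be the shortest element of $yW_P$. Modulo the classes $[\mathrm{St}_{y'}]$ with $y'W_P<yW_P$, the classes $[\mathrm{St}_{yu}]$, $u\in W_P$, span a right $W_P$-module. It is isomorphic to $\mathbb C[W_P]$ via $[\mathrm{St}_{yu}]\mapsto z_u$.*

*Proof.* Restrict to the open part lying over $IyP/P$. By homogeneity under $I$, it is enough to look over the point $yP$. Since $y$ is shortest, the reduction map $\mathfrak n\cap\mathrm{Ad}(y)\operatorname{Lie}P\to\operatorname{Lie}G_P$ has image $\mathfrak n_P$. The part of $\mathrm{St}$ over $yP$ is the pullback of $\mu_P^{-1}(\mathfrak n_P)$ along this linear surjection. Now apply smooth pullback and (S2). □

Let $\widetilde{\mathrm{St}}\subset\mathfrak n\times G(F)$ be the preimage of $\mathrm{St}$. It carries the involution
$$\iota(\xi,g)=(\mathrm{Ad}(g^{-1})\xi,\ g^{-1}),$$
which exchanges $\widetilde{\mathrm{St}}_x$ and $\widetilde{\mathrm{St}}_{x^{-1}}$. Put $\iota[\mathrm{St}_x]=[\mathrm{St}_{x^{-1}}]$, and define a left action on $\mathcal A$ by $u\cdot z=\iota(\iota(z)\cdot u^{-1})$.

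**Proposition 9.** *The left and right actions commute. The map $u\mapsto[\mathrm{St}_1]\cdot u$ is an isomorphism of bimodules $\mathbb C[W_{\rm aff}]\to\mathcal A$. The element $z_x$ corresponding to $[\mathrm{St}_x]$ is $x$ plus a combination of smaller elements in the Bruhat order.*

*Proof.* Let $s,s'$ be simple reflections, with minimal parahorics $P,Q$. Take $\Omega$ with $s\Omega=\Omega=\Omega s'$. Let $\mathcal Y$ consist of the pairs $(\xi,g)$ with $g\in I\Omega I$ and $\xi\in\operatorname{Lie}P\cap\mathrm{Ad}(g)\operatorname{Lie}Q$ topologically nilpotent. Reducing $\xi$ and $\mathrm{Ad}(g^{-1})\xi$ gives a map
$$[P\backslash\mathcal Y/Q]\to[\mathcal N_P/G_P]\times[\mathcal N_Q/G_Q].$$
Its base change by $\mu_P\times\mu_Q$ is $[I\backslash\widetilde{\mathrm{St}}_\Omega/I]$.

We get a finite type model by taking $\xi$ modulo $t^n\operatorname{Lie}P$, taking $g$ modulo $Q$, and letting $P$ act through a quotient of finite type. On this model, the Springer action of $s'$ is our right action. On the mirror model, obtained using $\iota$, the Springer action of $s$ is our left action.

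Now take $\xi$ modulo $t^{n'}\operatorname{Lie}P$ for large $n'$, and $g$ modulo a deep congruence subgroup of $Q$. The resulting scheme maps to both models by smooth surjections with connected fibers, compatibly with the evaluation maps. So both operators can be computed on this scheme, where they commute by Section 2.1.

By Lemma 8, if $xs>x$ then $[\mathrm{St}_x]\cdot s$ equals $[\mathrm{St}_{xs}]$ plus lower terms. By induction, $[\mathrm{St}_1]\cdot x$ equals $[\mathrm{St}_x]$ plus lower terms. Finally,
$$s\cdot[\mathrm{St}_1]=[\mathrm{St}_1]+[\mathrm{St}_s]=[\mathrm{St}_1]\cdot s .$$
Since the two actions commute, $u\cdot[\mathrm{St}_1]=[\mathrm{St}_1]\cdot u$ for every $u$. □

From now on we identify $\mathcal A$ with $\mathbb C[W_{\rm aff}]$. Then $\iota$ is the anti-involution $u\mapsto u^{-1}$. For $u\in W_P$, the notation $z_u$ agrees with (S2).

3.2. **S-cells.**

**Lemma 10.** *For each $x$ there is a unique class $\sigma(x)$ such that $\chi(\mathfrak n\cap\mathrm{Ad}(x)\mathfrak n)$ is dense in $X_{\sigma(x)}$. A point $(\xi,q)\in\mathrm{St}(\mathbb C)$ is generic in some $\mathrm{St}_x$ with $\sigma(x)=w$ if and only if*

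1. *$\xi$ is a generic point of a component of $\mathfrak n\cap\chi^{-1}(X_w)$, and*
2. *$q$ has transcendence degree $\delta_w$ over $k(\xi)$.*

*Proof.* Let $(\xi,q)$ be generic in $\mathrm{St}_x$. Then $\xi$ is regular semisimple, because $\mathfrak n\cap\mathrm{Ad}(x)\mathfrak n$ is a lattice. Let $S$ be the stratum containing $\chi(\xi)$. The closure $Y$ of $\mathrm{pr}(\mathrm{St}_x)$ is fp, has generic point $\xi$, and lies in $\chi^{-1}(\overline S)$. In a sufficiently fine model, (A3) and (A2) give
$$D=\dim Y+\operatorname{trdeg}_{k(\xi)}q\ \le\ (D-\operatorname{codim}S)+\delta(S)\ \le\ D .$$
So equality holds throughout. Thus $S$ is shallow, of some type $w$, and (1) and (2) hold. By (A3), $Y$ dominates $X_w$.

Conversely, assume (1) and (2), and let $x$ be such that $q\in IxI/I$. The point $(\xi,q)$ has transcendence degree at least $D$ in every sufficiently fine model. Hence it is generic in $\mathrm{St}_x$. □

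Clearly $\sigma(x^{-1})=\sigma(x)$. Define
$$J_{\le w}=\operatorname{span}\{z_x\mid\sigma(x)\le w\},\qquad J_{<w}=\operatorname{span}\{z_x\mid\sigma(x)<w\}.$$

For a closed fp subset $Y\subset\mathfrak n$, let $\mathcal A_Y$ be the span of the $z_x$ with $\mathrm{pr}(\mathrm{St}_x)\subset Y$. This is the homology of $\mathrm{pr}^{-1}(Y)$ in degree $2D$, so it is a right ideal. In particular $J_{\le w}$ and $J_{<w}$ are right ideals. They are stable under $\iota$, so they are two-sided. Put
$$M_w=J_{\le w}/J_{<w}.$$

3.3. **Relative positions of components.** Fix $w$ and a generic $\gamma$ of type $w$. We drop the subscript from $\Pi_w,\pi_w,V_w$.

Write $\mathrm{pos}(g_1I,g_2I)=x$ if $g_1^{-1}g_2\in IxI$. For components $C_1,C_2$ of $\mathrm{Fl}_\gamma$, let $\mathrm{pos}(C_1,C_2)$ be the value taken on a dense open subset of $C_1\times C_2$.

The group $\mathcal G$ acts on triples $(\gamma',q_1,q_2)$ with $q_1,q_2\in\mathrm{Fl}_{\gamma'}$. For $\sigma(x)=w$, let $\mathcal T_x$ be the orbit of $(\xi,I,q)$, where $(\xi,q)$ is any generic point of $\mathrm{St}_x$. On $\mathcal T_x$ we have $\mathrm{pos}(q_1,q_2)=x$. Call a triple *good* if it belongs to some $\mathcal T_x$ with $\sigma(x)=w$.

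**Lemma 11.**

1. *Exchanging $q_1$ and $q_2$ maps $\mathcal T_x$ to $\mathcal T_{x^{-1}}$.*
2. *Let $(\gamma,q_1,q_2)\in\mathcal T_x$. Then $q_2$ lies on exactly one component $C_2$. For any component $C$ and very general $q\in C$, the triple $(\gamma,q_1,q)$ is good. If $C=C_2$, it belongs to $\mathcal T_x$.*
3. *The set $\sigma^{-1}(w)$ is nonempty, and each $\mathcal T_x$ contains a triple with first entry $\gamma$.*

*Proof.* (1) Take $(\xi,g)$ generic in $\widetilde{\mathrm{St}}_x$. Then $g^{-1}$ carries $(\xi,gI,I)$ to $(\mathrm{Ad}(g^{-1})\xi,I,g^{-1}I)$. The latter comes from the generic point $\iota(\xi,g)$ of $\widetilde{\mathrm{St}}_{x^{-1}}$.

(2) Acting by $\mathcal G$, we may replace the triple by $(\xi,I,q_2)$ with $(\xi,q_2)$ generic. The components of $\mathrm{Fl}_\xi$ are defined over $\overline{k(\xi)}$ and have dimension $\delta_w$. A point of transcendence degree $\delta_w$ over $k(\xi)$ lies on exactly one of them. Such points are very general on each component, and those on a given component are conjugate under $\mathrm{Aut}(\mathbb C/\overline{k(\xi)})$. Now apply Lemma 10.

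(3) The first claim follows from Lemma 10. For the second, note that $\xi$ is generic of type $w$, so it is $\mathcal G$-conjugate to $\gamma$. □

**Proposition 12.** *Relative position induces a bijection*
$$(\mathrm{Comp}(\gamma)\times\mathrm{Comp}(\gamma))/\pi\ \longrightarrow\ \sigma^{-1}(w).$$
*The lattice $\Lambda$ is normal of finite index in $\pi$, and the stabilizer $\pi_C$ of each component is finite.*

*Proof.* Suppose $(\gamma,q_1,q_2)\in\mathcal T_x$ with $q_i\in C_i$. For very general $q'\in C_2$ we have $(\gamma,q_1,q')\in\mathcal T_x$. For each such $q'$, Lemma 11(1) and (2) give $(\gamma,q,q')\in\mathcal T_x$ for very general $q\in C_1$. So the locus $\mathrm{pos}=x$ is dense in $C_1\times C_2$, that is,
$$\mathrm{pos}(C_1,C_2)=x. \tag{1}$$

Every pair $(C_1,C_2)$ carries a good triple. Indeed, start from any good triple with first entry $\gamma$. Move its last point to a very general point of $C_1$, exchange the two points, and move the last point to a very general point of $C_2$.

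By (1), $\mathrm{pos}$ therefore takes values in $\sigma^{-1}(w)$. It is onto by Lemma 11(3). Two pairs with the same position $x$ carry triples in the same orbit $\mathcal T_x$. These triples are conjugate under $\Pi$. Since each of their points lies on a unique component, the two pairs are conjugate as well. This proves the bijection.

Now fix a good triple $(\gamma,q_1,q_2)$ with $q_1\in C_1$. By (1) and Lemma 11(2),
$$\mathrm{pos}(C_1,C)=\mathrm{pos}(q_1,q)\quad\text{for general }q\in C. \tag{2}$$
The components $C$ with a given value of $\mathrm{pos}(C_1,C)$ thus lie in one translated Schubert variety, so there are finitely many. Hence $\pi_{C_1}$ has finite orbits on $\mathrm{Comp}(\gamma)$.

The group $\Pi$ normalizes $\Lambda$. It preserves the Killing form on cocharacters, so it acts on $\Lambda$ through a finite group. Let $\pi'\subset\pi$ be the finite index subgroup that centralizes $\Lambda$ and preserves each $\Lambda$-orbit of components.

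Take $u\in\pi'$. After multiplying by an element of $\Lambda$, we may assume $uC_1=C_1$. For any $C$ we have $uC=\lambda C$ with $\lambda\in\Lambda$, and then $u^nC=\lambda^nC$. This orbit is finite and $\Lambda$ acts freely, so $\lambda=1$. Hence $u=1$, and $\pi'=\Lambda$. The stabilizers meet $\Lambda$ trivially, so they are finite. □

We regard $(V\otimes V)_\pi$ as a bimodule, with $W_{\rm aff}$ acting on the left through the first factor and on the right through the second.

**Proposition 13.** *The formula*
$$\Theta(z_{\mathrm{pos}(C_1,C_2)})=\frac{[C_1\otimes C_2]}{|\pi_{C_1}\cap\pi_{C_2}|}$$
*defines an isomorphism of bimodules $\Theta:M_w\to(V\otimes V)_\pi$.*

*Proof.* By Proposition 12, $\Theta$ takes a basis to a basis. It intertwines $\iota$ with the exchange of the two factors. So it suffices to prove right equivariance.

By Lemma 10, $M_w$ is the sum of the images of the right ideals $\mathcal A_Y$, where $Y$ runs over the components of $\mathfrak n\cap\chi^{-1}(X_w)$. Fix $Y$ and a generic point $\xi\in Y$. Restriction to the fiber over $\xi$ gives a map
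$$r_\xi:\mathcal A_Y\to H_{2\delta_w}(\mathrm{Fl}_\xi),$$
which is right equivariant by generic base change.

If $\mathrm{pr}(\mathrm{St}_x)$ is not dense in $Y$, then $\sigma(x)<w$ and $r_\xi(z_x)=0$. Otherwise $r_\xi(z_x)$ is the sum of the components of $\mathrm{Fl}_\xi$ whose general point lies in $IxI/I$. Each has multiplicity one, because we are in characteristic zero.

Use an element of $\mathcal G$ to move $\xi$ to $\gamma$. It moves the base point $I$ to the point $q_1$ of a good triple, lying on a component $C_1$. By (2) and Proposition 12, for $x=\mathrm{pos}(C_1,C_2)$ we get
$$r_\xi(z_x)=\sum_{C\in\pi_{C_1}\cdot C_2}C .$$
Therefore $\Theta(z)=|\pi_{C_1}|^{-1}[C_1\otimes r_\xi(z)]$ for all $z\in\mathcal A_Y$. This expression is right equivariant. □

## 4. PROOFS

4.1. **Supports.**

**Proposition 14.** *Let $\sigma(x)=w$, and let $\gamma$ be arbitrary. Then $z_x$ acts by zero on $H_m(\mathrm{Fl}_\gamma)$ unless $\chi(\gamma)\in X_w$ and $m\ge2\delta_w$.*

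*Proof.* Since $\iota(z_x)=z_{x^{-1}}$, we may work with the right action. We first describe that action by a correspondence.

Fix $\Omega$ and $n$ as in Section 3.1. Let $\bar I$ be a finite type quotient of $I$ through which $I$ acts on $\mathfrak n/t^n\mathfrak n$ and on $I\Omega I/I$. We have a proper map to a smooth stack,
$$p:[(\mathrm{St}_\Omega/t^n\mathfrak n)/\bar I]\to\mathcal M=[(\mathfrak n/t^n\mathfrak n)/\bar I].$$
An element $z\in\mathcal A$ supported on $\Omega$ is a Borel–Moore class of degree $2\dim\mathcal M$ on the source. Equivalently, it is a morphism $z:\omega_{\mathcal M}\to p_*\omega$.

Let $K\subset\mathrm{Fl}_\gamma$ be a projective subvariety. Define $f:K\to\mathcal M$ by $hI\mapsto\mathrm{Ad}(h^{-1})\gamma$. The base change of $p$ along $f$ has source
$$K_\Omega=\{(q_1,q_2)\in K\times\mathrm{Fl}_\gamma\mid\mathrm{pos}(q_1,q_2)\in\Omega\}.$$
Apply $f^!$ to $z$, take hypercohomology, and push forward along the second projection. We get
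$$H_m(K)\to H_m(K_\Omega)\to H_m(\mathrm{Fl}_\gamma),\qquad v\mapsto v*z .$$
This is unchanged when $\Omega$ or $n$ is enlarged, and $v*z_1=v$. By the compatibilities of Section 2.1, $v*(z\cdot u)=(v*z)\cdot u$ for $u\in W_{\rm aff}$. Hence $v*z=v\cdot z$ for every $z$.

Now take $z=z_x$. Let $i:\mathcal Y\to\mathcal M$ be the closed substack given by the closure of $\mathrm{pr}(\mathrm{St}_x)$. It has codimension $\delta_w$, by Lemma 10. The morphism $z_x$ factors through a complex supported on $\mathcal Y$, hence through $i_*i^*\omega_{\mathcal M}$. So the map $v\mapsto v*z_x$ factors through
$$H^{-m}\big(K,\ f^!i_*\mathbb C_{\mathcal Y}[2\dim\mathcal M]\big)\ \cong\ H^m\big(K,\ f^*i_*\omega_{\mathcal Y}[-2\dim\mathcal M]\big)^* .$$
If $\chi(\gamma)\notin X_w$, then $f(K)$ misses $\mathcal Y$ and this group vanishes. It also vanishes for $m<2\delta_w$, because the stalks of $\omega_{\mathcal Y}[-2\dim\mathcal M]$ lie in degrees at least $2\delta_w$. □

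4.2. **The correspondence.** The groups $W_{\rm aff}$ and $\pi_w$ are finitely generated and virtually abelian. So their irreducible representations are finite dimensional, and their group algebras are noetherian.

**Lemma 15.** *For $E\in\mathrm{Irr}(W_{\rm aff})$ there is a unique class $w(E)$ such that $J_{\le w}E\ne0$ if and only if $w(E)\le w$.*

*Proof.* Choose $w_0$ minimal with $J_{\le w_0}E\neq0$, and suppose $J_{\le w}E\ne0$. Then $J_{\le w_0}J_{\le w}E=E$. The product lies in $J_{\le w_0}\cap J_{\le w}$, which is spanned by the $z_x$ with $\sigma(x)\le w_0$ and $\sigma(x)\le w$. One of these acts nontrivially, so minimality gives $w_0\le w$. The converse is clear. □

We take this as the definition of $w(E)$, and verify below that it agrees with Theorem 3(1). Some $z_x$ with $\sigma(x)=w(E)$ acts nontrivially on $E$. So **Theorem 4** follows from Proposition 14.

Proposition 14 also shows that $J_{<w}$ kills $V_w$. Hence $M_w$ acts on each $V_{w,\rho}$. Call $(w,\rho)$ *relevant* if this action is nonzero.

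**Lemma 16.** *Let $(w,\rho)$ be relevant. Then $R=\{c\in V_{w,\rho}\mid J_{\le w}c=0\}$ is the unique maximal submodule of $V_{w,\rho}$. The quotient $L(w,\rho)$ satisfies $w(L(w,\rho))=w$. Distinct relevant pairs give non-isomorphic modules.*

*Proof.* Write $V_\rho=V_{w,\rho}$, and choose dual bases $e_i,e_i^*$ of $\rho,\rho^*$. Composing $\Theta$ with
$$[v\otimes v']\mapsto\sum_i[v\otimes e_i]\otimes[v'\otimes e_i^*]$$
gives a bimodule map $\theta_\rho:M_w\to V_\rho\otimes V_{\rho^*}$.

For distinct $\rho_1,\dots,\rho_r$, the map $\bigoplus_j\theta_{\rho_j}$ is surjective. To see this, replace $v'$ by its translates under $\mathbb C[\pi]$, and use that $\mathbb C[\pi]$ surjects onto $\prod_j\mathrm{End}(\rho_j^*)$. Also, $V_\rho$ and $V_{\rho^*}$ have the same dimension, since $V$ is a permutation module with finite stabilizers.

Take $a,c\in V_\rho$ and $b,d\in V_{\rho^*}$ with $d\ne0$. Choose $m,m'\in M_w$ with $\theta_\rho(m)=a\otimes b$ and $\theta_\rho(m')=c\otimes d$. Computing $\theta_\rho(mm')$ in two ways gives
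$$(mc)\otimes d=a\otimes(b\cdot m').$$
Taking $a=0$ shows that the action of $M_w$ on $V_\rho$ factors through $\theta_\rho$. Taking $a\ne0$ shows that $b\cdot m'$ is a multiple of $d$. So there is a bilinear form $\beta$ such that $a\otimes b$ acts by
$$c\mapsto\beta(b,c)\,a .$$

Consequently $M_wc=V_\rho$ for every $c\notin R$. Thus $R$ is the unique maximal submodule, and $M_w$ acts nontrivially on the quotient. Since $J_{<w}$ acts by zero, $w(L(w,\rho))=w$.

Finally, let $(w,\rho')$ be relevant with $\rho'\ne\rho$. By joint surjectivity, some element of $\ker\theta_{\rho'}$ acts nontrivially on $L(w,\rho)$. It kills $L(w,\rho')$, so the two modules are not isomorphic. □

**Lemma 17.** *Every $E\in\mathrm{Irr}(W_{\rm aff})$ is $L(w(E),\rho)$ for some $\rho$ with $(w(E),\rho)$ relevant.*

*Proof.* Let $w=w(E)$. Then $E$ is a quotient of $M_w\otimes_{\mathcal A}E$. This space is finite dimensional, because $M_w$ is a finitely generated right $\mathcal A$-module. By Proposition 13 it equals $(V\otimes N)_\pi$, where $N=V\otimes_{\mathcal A}E$ is a finitely generated $\mathbb C[\pi]$-module.

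The central subalgebra $\mathbb C[\Lambda]^\pi\subset\mathbb C[\pi]$ acts on $(V\otimes N)_\pi$ through $N$. Its annihilator $\mathfrak a$ has finite codimension, and
$$(V\otimes N)_\pi=(V\otimes N/\mathfrak aN)_\pi .$$
Since $\mathbb C[\pi]$ is finite over $\mathbb C[\Lambda]^\pi$, the module $N/\mathfrak aN$ is finite dimensional. Taking a composition series of it, we see that $E$ is a composition factor of some $V_{w,\rho}$.

As $J_{\le w}E\ne0$, this pair is relevant and $E$ is not a factor of $R$. Hence $E=L(w,\rho)$. □

*Proof of Theorem 3(1) and (2).* By Lemma 17, $E$ is a subquotient of $V_{w(E)}$. If $E$ is a subquotient of $V_w$, then Theorem 4 shows that $X_{w(E)}$ contains a generic point of $X_w$. So $w\le w(E)$.

If $E$ is a factor of $V_{w(E),\rho}$, the last paragraph of the proof of Lemma 17 gives $E=L(w(E),\rho)$. So $\rho$ is unique by Lemma 16, and the same lemma shows that $E$ is the unique irreducible quotient.

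A factor $E'$ of $R$ satisfies $w(E')\ge w(E)$ by the first paragraph. It is killed by $J_{\le w(E)}$, so the inequality is strict. □

4.3. **Parahoric subgroups.** Fix a Levi splitting $G_P\subset P$ over $k$. For $u\in W_P$ we have
$$\mathfrak n\cap\mathrm{Ad}(u)\mathfrak n=(\mathfrak n_P\cap\mathrm{Ad}(u)\mathfrak n_P)\oplus\operatorname{Lie}P^+ .$$
The $P$-saturation of this space is dense in $\overline{O(u)}+\operatorname{Lie}P^+$. Therefore $\sigma(u)=\mathrm{KL}_G^P(O(u))$.

It follows that $\chi(O+\operatorname{Lie}P^+)$ is dense in $X_w$, where $w=\mathrm{KL}_G^P(O)$. Comparing codimensions in (S2) and Lemma 10 gives $\delta_w=d_O$. By (S2), the central idempotent of $E_{O,\varphi}$ satisfies
$$\varepsilon_{O,\varphi}\in J_{\le w}. \tag{3}$$

*Proof of Theorem 5.* Part (1) follows from (3) and Lemma 15.

(2) The density just proved shows that $\gamma$ is generic of type $w$. Put $\mathcal D=\mathrm{Fl}_\gamma^{P,O}$. The fiber of $\mathrm{Fl}_\gamma$ over a point of $\mathcal D$ is a copy of $\mathcal B_e$. Its dimension is $d_O=\delta(\gamma)$, so its components are components of $\mathrm{Fl}_\gamma$. Hence $\mathcal D$ is discrete. No smaller orbit occurs as a reduction of $\gamma$, since its Springer fiber would have dimension greater than $\delta(\gamma)$.

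Choose a component of $\mathcal B_e$. It gives components $C$ and $C'$ over any two points of $\mathcal D$, and $\mathrm{pos}(C,C)=\mathrm{pos}(C',C')$. By Proposition 12, $C$ and $C'$ are conjugate under $\Pi_w$. So $\Pi_w$ is transitive on $\mathcal D$.

If $(u,\tau)\in\Pi_w$ fixes the base point, then $u\in P$. Since $\tau(e)=e$, the image of $u$ in $G_P$ centralizes $e$. This defines a homomorphism $\Pi_P\to A(e)$, through which $\Pi_P$ permutes the components of $\mathcal B_e$.

Let $u\in G_P(k)$ centralize $e$. Then $\mathrm{Ad}(u^{-1})\gamma$ is another generic point of $e+\operatorname{Lie}P^+$, so it equals $\tau(\gamma)$ for some $\tau$. Thus $(u,\tau)\in\Pi_P$, and the homomorphism is onto.

(3) By (S1), the $E_{O,\varphi}$-isotypic part of $V_w$ comes entirely from the fibers over $\mathcal D$. Their top homology is
$$\mathrm{Ind}_{\Pi_P}^{\Pi_w}H_{2d_O}(\mathcal B_e).$$
So the multiplicity space in $V_{w,\rho}$ is $(\varphi\otimes\rho)_{\Pi_P}$. The image of $\Pi_P$ in $\pi_w$ is finite, since it preserves a finite nonempty set of components. Hence coinvariants and invariants have the same dimension.

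If this dimension is nonzero, then $(w,\rho)$ is relevant by (3) above. The idempotent $\varepsilon_{O,\varphi}$ kills $R$, so the whole multiplicity occurs in $L(w,\rho)$.

(4) Characters of $T=I/I^+$ define line bundles on $\mathrm{Fl}$. For any $\gamma$ and $d$, pairing with their Chern classes gives a map
$$\mathcal J_d:H_{2d}(\mathrm{Fl}_\gamma)\to\mathrm{Sym}^d(\mathfrak t).$$
For each parahoric $Q$, these classes are pulled back from $[\widetilde{\mathcal N}_Q/G_Q]$. The Springer action on the cohomology of that stack is the natural action on $\mathrm{Sym}(\mathfrak t^*)$. So $\mathcal J_d$ is $W_{\rm aff}$-equivariant, with $W_{\rm aff}$ acting on the target through $W$.

For our generic $\gamma$ and $d=\delta_w$, the map $\mathcal J_d$ is $\Pi_w$-invariant, because intersection numbers are. Its image is therefore a semisimple quotient of $V_{w,1}$. By (S3) the image contains the distinguished copy of $E_O$.

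The pair $(w,1)$ is relevant by part (3). So Lemma 16 shows that the image is $L(w,1)$. Being irreducible, it is generated by $E_O$, and hence equals $j_{W_P}^WE_O$. □

4.4. **Every class occurs.** We now prove Theorem 3(3). This is the only place where we quote a result proved case by case: every elliptic class lies in the image of the Kazhdan–Lusztig map [21, Theorem 1.14].

Given $w$, choose a standard Levi subgroup $M$ such that $w$ meets $W_M$ in an elliptic class. That class is $\mathrm{KL}_M(O)$ for some nilpotent orbit $O$ of $M$. Let $P\subset G(\mathcal O)$ be the parahoric subgroup with $G_P=M$. By (S2),
$$\varepsilon:=\varepsilon_{O,1}=\sum_{u\in W_M,\ O(u)\subset\overline O}c_uz_u ,$$
and $c_u\ne0$ for some $u$ with $O(u)=O$.

Choose $N$ such that $X_w$ is stable under translation by $t^N\mathfrak c[[t]]$. Choose a cocharacter $\lambda$, central in $M$, with $\langle\alpha,\lambda\rangle\ge N$ for all positive roots $\alpha$ outside $M$. We regard $\lambda$ as an element of $W_{\rm aff}$, written multiplicatively.

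**Lemma 18.** *Let $n\ge1$ and $u\in W_M$. If $O(u)\subset\overline O$, then $\sigma(\lambda^nu)\le w$. Equality holds if $O(u)=O$.*

*Proof.* Put $\mathfrak l=(\mathfrak n_P\cap\mathrm{Ad}(u)\mathfrak n_P)+t\mathfrak m[[t]]$. Apply [5, Proposition 18] to $M$. It shows that the image of $\overline O+t\mathfrak m[[t]]$ in the Chevalley base of $M$ has the same closure as the image of the topologically nilpotent part of a Cartan subalgebra of type $\mathrm{KL}_M(O)$. In $\mathfrak g$, that Cartan subalgebra has type $w$. Hence $\chi(\mathfrak l)\subset X_w$, and $\chi(\mathfrak l)$ is dense in $X_w$ when $O(u)=O$.

The lattice $\mathfrak n\cap\mathrm{Ad}(\lambda^nu)\mathfrak n$ is the direct sum of $\mathfrak l$ and of integral lattices in the two opposite nilradicals. One of these two lattices lies in $t^N\mathfrak g[[t]]$. The other can be ignored when computing $\chi$ on the corresponding parabolic subalgebra. So for $\xi$ in this lattice, with component $\xi_M\in\mathfrak l$, we have
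$$\chi(\xi)\equiv\chi(\xi_M)\pmod{t^N}.$$
Thus the image of the lattice lies in $X_w$ and contains $\chi(\mathfrak l)$. □

By Lemma 18, the element
$$a=\sum_uc_uz_{\lambda u}$$
lies in $J_{\le w}$. We claim that no power of $a$ lies in $J_{<w}$.

Let $\ell_P(y)=\dim PyP/P$. Let $F_m\subset\mathcal A$ be the span of the $y$ with $\ell_P(y)\le m$. By Proposition 9, it is also the span of the corresponding $z_y$. The function $\ell_P$ is subadditive, so $F_mF_{m'}\subset F_{m+m'}$.

The element $\lambda^n$ commutes with $W_M$ and is shortest in its coset. Hence $P\lambda^nP/P$ is a single Schubert cell, of dimension $n\ell(\lambda)$, and all cosets below $\lambda^nW_M$ have smaller $\ell_P$. Lemma 8 and Proposition 9 now give
$$z_{\lambda^nu}\equiv z_{\lambda^n}z_u\equiv\lambda^nz_u\pmod{F_{n\ell(\lambda)-1}}.$$
In particular $a\equiv\lambda\varepsilon$ modulo $F_{\ell(\lambda)-1}$. Since $\varepsilon$ is an idempotent commuting with $\lambda$,
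$$a^n\equiv\lambda^n\varepsilon\equiv\sum_uc_uz_{\lambda^nu}\pmod{F_{n\ell(\lambda)-1}}.$$
So $z_{\lambda^nu}$ occurs in $a^n$ with coefficient $c_u$. Taking $u$ with $O(u)=O$ and $c_u\neq0$, Lemma 18 proves the claim.

The algebra $\mathcal A/J_{<w}$ is finite over a finitely generated central subalgebra, so its Jacobson radical is nilpotent. Hence $a$ acts nontrivially on some irreducible module $E$ killed by $J_{<w}$. This module has $w(E)=w$. □

4.5. **The corollaries.**

*Proof of Corollary 6.* (1) Let $A_\gamma=\pi_0(Z(\gamma))$. We use Yun's theorem [20, Theorems 1 and 2]. It provides a finite filtration of $H_*(\mathrm{Fl}_\gamma)$, stable under $W_{\rm aff}$ and $A_\gamma$. On the graded pieces, the center $\mathbb C[\mathbb X_*(T)]^W$ acts through the homomorphism to $\mathbb C[A_\gamma]$ induced by a surjection $\mathbb X_*(T)\to A_\gamma$.

By Clifford theory, $\rho|_{A_\gamma}$ is a sum of conjugate characters. These are either all trivial or all nontrivial. So $L(w,\rho)$ has the central character of the trivial representation exactly when $Z(\gamma)$ acts trivially on $\rho$.

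On an irreducible module with that central character, the lattice $\mathbb X_*(T)$ acts unipotently. Its fixed vectors form a nonzero submodule, so it acts trivially. The converse is clear. The quotient $\pi_w/\operatorname{im}Z(\gamma)$ is finite by Proposition 12.

(2) One implication is Theorem 4. For the other, write $E=j_{W_P}^WE_O$, and suppose $\chi(\gamma)\in X_{w(E)}$. The set $\chi(\overline O+\operatorname{Lie}P^+)$ is closed in the regular semisimple locus [5, Lemma 16]. So $\mathrm{Fl}_\gamma$ contains a Springer fiber $\mathcal B_{e'}$ with $e'\in\overline O$.

Components of $\mathcal B_e$, $e\in O$, specialize to cycles in $\mathcal B_{e'}$ with the same Chern numbers. By (S3), the image of $\mathcal J_{d_O}$ contains the distinguished copy of $E_O$. Hence it contains $E$. □

*Proof of Corollary 7.* The group $\pi_w/\operatorname{im}Z(\gamma)$ is transitive on $\mathcal D/Z(\gamma)$. Let $\rho$ be a constituent of this permutation representation. It has a nonzero $\Pi_P$-invariant vector, so $L(w,\rho)$ contains $E_O$ by Theorem 5(3).

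By Corollary 6(1), $L(w,\rho)$ is irreducible for $W=W_P$. Hence $L(w,\rho)=E_O=L(w,1)$, and $\rho=1$. So $\mathcal D/Z(\gamma)$ is a point. In particular,
$$\Pi_w/Z(\gamma)=\Pi_P/(Z(\gamma)\cap P).$$

Suppose $\varphi$ is trivial on the image of $Z(\gamma)\cap P$. Then $\varphi^*$ defines an irreducible representation $\rho$ of $\Pi_w/Z(\gamma)$. As in the proof of Theorem 5(3), the space $(V_w\otimes\rho)_{\Pi_w}$ contains $E_{O,\varphi}$. Since this space is nonzero, $\rho$ factors through $\pi_w$. Theorem 5(3) and Corollary 6(1) then give $L(w,\rho)=E_{O,\varphi}$.

Conversely, suppose $E_{O,\varphi}=L(w,\rho)$. Then $\rho$ is trivial on $Z(\gamma)$, and $\rho|_{\Pi_P}$ contains $\varphi^*$. So $\varphi$ is trivial on the image of $Z(\gamma)\cap P$. □

**Example 19.** Let $G=E_8$ and $O=E_8(a_7)$. Then $w=\mathrm{KL}_G(O)$ has characteristic polynomial $\Phi_6^4$ [19]. The group $A_\gamma$ has order $\Phi_6(1)^4=1$, so $Z(\gamma)$ is connected. Here $A(e)=S_5$, and six of its irreducible representations occur in the Springer correspondence.

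By Corollary 7, all six $E_{O,\varphi}$ have the same class $w$. Five of them therefore have nontrivial $\rho$, so monodromy cannot be omitted from Theorem 3. Since $|\mathrm{Irr}(W)|=|\underline W|$, it also follows that some pairs $(w',1)$ are not relevant, although $V_{w',1}$ is never zero.

It would be interesting to compare $E\mapsto w(E)$, for $E\in\mathrm{Irr}(W)$, with the map to strata that Lusztig defines in [18] using bad characteristic. We do not prove that they agree.
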